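# KPZ universality for last passage percolation with general weights near the axis

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\omega_{ij}$, $(i,j)\in\mathbb Z^2$, be i.i.d. and nonconstant, with $\mathbb Ee^{\delta|\omega|}<\infty$ for some $\delta>0$. Normalize them to have mean 0 and variance 1. For real $x\le y$ and integers $s<t$, let $L(x,s;y,t)$ be the maximal weight of an up-right path from $(\lfloor x\rfloor,s+1)$ to $(\lfloor y\rfloor,t)$. Set $L=-\infty$ if $y<x$. The limit shape $\mathfrak g(v)=\lim \mathbb EL(0,0;vn,n)/n$ is finite and concave. Given a direction $v$ and parameters $\chi,u,\alpha,\beta$, put
$$G_{[s,t]}(x,y)=\chi^{-1}\big[L(ux+vs,s;\,uy+vt,t)-\beta u(y-x)-\alpha(t-s)\big].\tag{1}$$

**Theorem.** There are $v_0<\infty$ and positive functions $\chi(v),u(v)$ on $[v_0,\infty)$, depending only on the weight law, such that the following holds. The shape $\mathfrak g$ is differentiable on $[v_0,\infty)$, and $\chi\sim\sqrt v$, $u\sim v$ as $v\to\infty$. Let $v=v_n\ge v_0$ be **any** sequence, for instance a constant. Take $\alpha=\mathfrak g(v)$ and $\beta=\mathfrak g'(v)$ in (1), and set
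$$\mathcal L_n(x,s;y,t)=n^{-1/3}G_{[\lfloor sn\rfloor,\lfloor tn\rfloor]}(2xn^{2/3},2yn^{2/3}).$$

1. $\mathcal L_n(0,0;\cdot,1)$ converges in law, uniformly on compact sets, to the top line of the parabolic Airy line ensemble. In particular, $(L(0,0;vn,n)-n\mathfrak g(v))/(\chi n^{1/3})$ converges to the GUE Tracy–Widom law.
2. Let $f\not\equiv-\infty$ be bounded above and equal to $-\infty$ off a compact set. Then $\sup_x[f(x)+\mathcal L_n(x,s;\cdot,t)]$ converges in law, uniformly on compact sets, to the KPZ fixed point started from $f$, at time $t-s$.
3. $\mathcal L_n$ converges to the directed landscape in finite-dimensional distributions.

**Previous results.** Dauvergne, Nica and Virág [DNV] proved uniform convergence to the Airy line ensemble, in all feasible parameter regimes, for geometric weights and related solvable models. Dauvergne and Virág [DV] deduced convergence of these models to the directed landscape of [DOV].

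For general weights, Bodineau and Martin [BM] proved the Tracy–Widom limit in $m\times m^a$ rectangles with $a<3/7$, that is, for $v\ge n^{4/3+\epsilon}$; see also Baik and Suidan [BS]. Bodineau and Martin suggested that refined coupling arguments might reach $a<3/4$. McKeown and Zhang [MZ] obtained the Airy line ensemble and the directed landscape, still for $a<3/7$. To my knowledge this was the best known range. Quastel and Sarkar [QS] treated certain perturbations of TASEP. Differentiability of $\mathfrak g$ is known under moment assumptions [JRS].

**What is new.** The Theorem covers every $a<1$, and also rectangles of fixed, sufficiently large aspect ratio. In the sector $v\ge v_0$, it removes exact solvability from the top-line case of the main theorem of [DNV] and from convergence to the directed landscape. I do not treat the lower lines of the ensemble, or directions near the diagonal.

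**Method.** We prove that the KPZ fixed point is stable under renormalization. Suppose a model is close to Brownian last passage percolation at scale $\ell$. The effect of one strip of height $\ell$ on much larger scales is governed, up to a summable error, by four numbers. We match these by adjusting the four normalizing constants, and the distance then contracts.

Several ideas are borrowed:

- strip-by-strip Lindeberg exchange [DZ];
- Brownian resampling (Corwin–Hammond);
- reduction to the top lines of a melon (Sarkar–Virág);
- control arguments for the strong Feller property (Hairer–Mattingly);
- moment matching (Tao–Vu) and the reverse heat flow (Erdős–Péché–Ramírez–Schlein–Yau), from random matrix theory.

## 2. Set-up

### Inputs

Let $\mathfrak B_N(x,y)$ be the last passage value from $x$ to $y$ across $N$ independent two-sided standard Brownian motions.

- **(I1)** The melon $\mathcal A_1>\dots>\mathcal A_N$ of these lines, opened at 0, is a Dyson Brownian motion [OY2]. For $0\le x\le y$ we have $\mathfrak B_N(x,y)=\mathcal A[(x,N)\to(y,1)]$. Moreover $\mathcal A[(x,N)\to(y,i)]=\mathcal A_i(y)-F_i$. Here $F_i$ is a sum of increments of the top $i$ lines of the melon of the environment reversed at $y$, over a partition of $[y-x,y]$ into $i$ intervals [DOV, §§4–5].
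- **(I2)** The time-$T$ values of the melons of the first $1,\dots,N$ lines have the joint law of the eigenvalues of the minors of a GUE matrix of variance $T$ [Ba, BGH].
- **(I3)** For unit-variance GUE, $N^{1/6}(\lambda_1-2\sqrt N)$ has uniformly exponential tails [LR]. Its distribution function converges locally uniformly to the Tracy–Widom one at rate $O(N^{-2/3})$ [JM]. Up to an additive error $N^\epsilon$, $N^{1/6}(2\sqrt N-\lambda_i)$ is comparable to $i^{2/3}$, except with superpolynomially small probability [EYY].
- **(I4)** If $Z$ is a Brownian motion with running maximum $M$, then $2M-Z$ is a Bessel(3) process. Given its path up to $t$, $M_t$ is uniform on $[0,2M_t-Z_t]$ (Pitman). If $Z$ is two-sided with drift $\mu>0$ and $M_t=\sup_{s\le t}Z_s$, then $Z-2M$ has the increments of a Brownian motion with drift $-\mu$ [OY1].

### Parameters

Put $\gamma=1/100$. Choose a small absolute constant $\kappa$, and then a much smaller one $\eta$. The scale $\ell$ is a large power of 2. Let $K$ and $t_0$ be the largest powers of 2 below $\ell^\kappa$ and $\ell^{1/4}$, and put
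$$\tau=\ell^\eta,\quad H=\tau^2,\quad J=\lceil\tau^3\rceil,\quad \Lambda=\tau^5,\quad D=\tau^8,\quad W=\tau^{25},\quad \Omega_t=t^{\gamma/20}/\tau .$$
Constants $C$ are absolute; in particular they do not depend on $\kappa$ or $\eta$. Factors depending only on $\eta$ are absorbed into powers of $\tau$.

*Negligible* means $O(\ell^{-A})$ for every $A$, and *w.o.p.* means outside an event of negligible probability. Uniform estimates are taken over ranges polynomial in $\ell$, by union bounds over fine grids. Moduli of continuity are used only at distances above $\ell^{-100}$. For an interval $I$, $aI$ is its concentric dilate.

### Kernels

Random kernels are multiplied independently, by $(SS')(x,z)=\sup_y[S(x,y)+S'(y,z)]$. The profiles $fS$ and $Sg$ are defined likewise. A function is *supported* in $I$ if it is $-\infty$ off $I$. Put
$$\langle f|S|g\rangle=\mathbb P\Big(\sup_{x,y}[f(x)+S(x,y)+g(y)]\le0\Big),$$
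and extend this linearly to formal linear combinations of kernel laws. For such a combination $E$, let $\|E\|_{t,R}$ be the supremum of $|\langle f|E|g\rangle|$ over all *tests*: pairs $f,g$, bounded above and supported in a common interval of length $Rt^{2/3}$.

### Models

We use three kinds of model. In each, $S^t$ denotes a block of thickness $t$, and blocks of equal thickness are spatial translates of each other in law.

- The lattice model (1), with $1\le v\le\ell^{11}$ and with $\chi/\sqrt v$, $u/v$, $\beta\sqrt v$, $\alpha/(2\sqrt v)$ in $[1/2,2]$. Its law has spatial period $1/u\le 2$.
- For $c\in[1/2,2]$ with $ct_0\in\mathbb Z$, the reference model
$$B^t(x,y)=\mathfrak B_{ct}(x,y+c^{1/3}t)-c^{1/3}(y-x)-2c^{2/3}t .$$
- For $\theta\in\mathbb R^4$ with $|\theta|\le K\ell^{-\gamma}$, and $\theta_4$ rounded to $(ct_0)^{-1}\mathbb Z$,
$$B_\theta^t(x,y)=e^{\theta_3}B^{(1+\theta_4)t}(x,y-\theta_2\ell^{-1/3}t)+\theta_1\ell^{-2/3}t .$$

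By (I2) and (I3), w.o.p. and uniformly,
$$|\mathfrak B_N(x,x+d)-2\sqrt{Nd}|\le(\log\ell)^C\sqrt d\,N^{-1/6}.\tag{2}$$
Let $\Phi_t(d)=\sup\{\lambda d-\lambda^2t:|\lambda|\le\Omega_tt^{-1/3}\}$. This equals $d^2/4t$ when $|d|\le2\Omega_tt^{2/3}$. Consider the tail condition

**(T$_t$)** For all $x,d$ and $z\ge1$,
$$\mathbb P\big(S^t(x,x+d)+\Phi_t(d)>z\sqrt\tau\,t^{1/3}\big)\le2e^{-z^{1/20}}.$$
The corresponding lower tail bound holds when $|d|\le2\Omega_tt^{2/3}$.

By (I2) and (I3), $B$ and $B_\theta$ satisfy this for $t_0\le t\le K^3\ell$. Call $S$ **$\varepsilon$-close** to $B$ at scale $\ell$ if, for all dyadic $t\in[t_0,\ell]$, it satisfies (T$_t$) and
$$\|S^t-B^t\|_{t,W}\le\varepsilon(\ell/t)^{1/6}.\tag{3}$$
We always take $\ell^{-\gamma}\le\varepsilon\le K\ell^{-\gamma}$, so (3) is vacuous for $t<\ell^{3/4}$.

**Main Proposition.** Suppose $G$ is $\ell^{-\gamma}$-close to $B$ at scale $\ell$. Then there are $c',\rho,\rho',\alpha',\beta'$ with
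$$|c'-c|+|\rho-1|+|\rho'-1|+\ell^{1/3}|\beta'|+\ell^{2/3}|\alpha'|\le\ell^{-\gamma/2}\tag{4}$$
such that $[G^t(\rho x,\rho y)-\beta'(y-x)-\alpha't]/\rho'$ is $(K\ell)^{-\gamma}$-close, at scale $K\ell$, to the reference model with parameter $c'$.

The new model again has the form (1), with the same $v$. Sections 3–7 prove this proposition, and Section 8 deduces the Theorem.

## 3. Localization

Consider a product of boundedly many blocks, each satisfying (T) at all dyadic scales from $t_0$ up to its thickness. Split it into dyadic pieces. Using a common $\lambda$ for the upper bound and a straight path for the lower bound, we find that w.o.p. every sub-block of thickness $t\in t_0\mathbb N$ satisfies
$$S(x,x+d)\le\tau t^{1/3}-\Phi_t(d),\qquad S(x,x+d)\ge-\tau t^{1/3}-\frac{d^2}{4t}\quad(|d|\le2\Omega_tt^{2/3}).\tag{5}$$
The restriction on $d$ applies only to the second inequality. Call $f$ *$(H,t)$-regular* if $|f(x)-f(y)|\le H(t^{1/3}+|x-y|t^{-1/3})$.

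**Lemma 1.** Let $S$ be such a product, of thickness $T$. Let $f,g$ be supported in an interval $I$ of length $RT^{2/3}$, where $\tau\le R\le\Omega_T/\log\ell$. W.o.p.:

(a) Every path within $T^{1/3}$ of optimal for $f+S+g$ lies in $2I$ at the junctions between blocks.

(b) For $t_0\le t\le T/R^3$, the profiles $fS$ and $Sg$ are $(C\tau,t)$-regular on $100I$.

(c) If $T\ge t_0^2$ and $|y-x|\le\Lambda T^{2/3}$, optimal paths for $S(x,y)$ stay within $2\Lambda T^{2/3}$ of $x$.

*Proof.* For endpoints $x,y$ put $\lambda=(y-x)/2T$. Apply (5) with slopes $\lambda\pm\sqrt\tau T^{-1/3}$ on the two sides of a junction, and compare with the lower bound for $S(x,y)$. This shows that a nearly optimal path passes within $3\sqrt\tau T^{2/3}$ of the chord, proving (a).

Now bisect repeatedly, at multiples of $t_0$. The slope of an optimal path across a resulting piece of thickness $t$ differs from that of the chord by at most $C\sqrt\tau t^{-1/3}$. So all slopes stay in the range allowed in (5), and the total deviation is at most $C\sqrt\tau T^{2/3}$. Inside a piece of thickness $t_0$, monotonicity of paths allows a further deviation of only $Ct_0$. This proves (c).

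In (b), the last piece with thickness in $[t,4t]$ has displacement at most $C\sqrt\tau t^{2/3}$. By (5), moving its endpoint by at most $t^{2/3}$ costs at most $C\tau t^{1/3}$. ∎

We use (a), usually without comment, to restrict intermediate profiles to any set containing $2I$.

Now let $f,g$ be supported in an interval of length at most $\ell^2$, on which one of them is $(H,t)$-regular. Let $S$ have thickness $t$. By (5), w.o.p. only pairs with $|y-x|\le\Lambda t^{2/3}$ matter, and
$$|\sup(f+S+g)-\sup(f+g)|<\Lambda t^{1/3}.\tag{6}$$
Cut the interval into cells of length $10\Lambda t^{2/3}$. If $\sup(f+g)\le\Lambda t^{1/3}$, let $\mathcal N_t(f,g)$ count the cells on which $\sup(f+g)>-\Lambda t^{1/3}$. Otherwise put $\mathcal N_t=0$.

**Lemma 2.** For such $f,g$, and products $S,S'$ of thickness $t\ge t_0^2$, up to a negligible error,
$$|\langle f|S-S'|g\rangle|\le C\,\|S-S'\|_{t,W}\;\mathcal N_t(f,g).$$

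*Proof.* Rescale to $t=1$, suppose $g$ is regular, and call the norm $\delta$. By (6) we may assume $\mathcal N_t\ge1$, and then that $\delta<1/300$.

Let $E_i$ be the event that $f(x)+S(x,y)+g(y)\le0$ for all $x$ in cell $i$ and $|y-x|\le\Lambda$, where $S(x,y)$ is computed using paths within $2\Lambda$ of $x$. These events are 1-dependent. Put $Z(P)=\mathbb P(\bigcap_{i\in P}E_i)$, and define $Z'$ from $S'$. Up to negligible errors, $Z(\text{all cells})=\langle f|S|g\rangle$, and $|Z(P)-Z'(P)|\le\delta$ for runs $P$ of at most $5\tau^2$ cells.

Call a cell *safe* if its failure probability is at most $1/100$ in both models. If more than $\tau$ cells are unsafe, both total probabilities are negligible. Otherwise, pad both ends with empty cells and choose runs $P_1<P_2<\cdots$ of $n=\lceil\tau\rceil$ safe cells. We can arrange that the first and last lie in the padding, and that the hull $\bar P_j$ of $P_j\cup P_{j+1}$ has at most $5\tau^2$ cells.

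Let $F=\bigcap_{i\in P_j}E_i$, and let $E,E'$ depend on cells to the left and right of $P_j$ respectively. Then
$$|\mathbb P(EFE')\mathbb P(F)-\mathbb P(EF)\mathbb P(FE')|\le2(0.3)^n,\qquad \mathbb P(F)\ge0.98^n.$$
For the first bound, expand each $F$ by inclusion–exclusion. The terms are indexed by pairs of subsets of $P_j$. If some index lies in neither subset, both probabilities factor there. Exchanging the subsets to the right of the first such index then matches the terms of the two products. Each product has $3^n$ remaining terms, each at most $100^{-n/2}$. The second bound follows by induction from $Z[a,i]\ge Z[a,i-1]-Z[a,i-2]/100$.

Let $Z_j$ be the probability of all events up to the end of $P_j$. We obtain $Z_{j+1}=Z_jZ(\bar P_j)/Z(P_j)$ up to a negligible error. The ratio is at most 1, and $Z_j\le Z(P_j)$. Hence $|Z_j-Z_j'|$ grows by at most $2\delta$ per step, and it grows negligibly if $\bar P_j$ contains no counted cell. ∎

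**Lemma 3.** Let $S$ be $\varepsilon$-close. For dyadic $t\in[\ell^{3/4},K^3\ell]$, condition (T$_t$) holds, and
$$\|S^t-B^t\|_{t,R}\le\varepsilon R^7\max\{(\ell/t)^{1/6},(t/\ell)^2\}\qquad(\tau\le R\le\Omega_t/\log^2\ell).\tag{7}$$

*Proof.* We induct on $t$. First suppose (T) holds up to $t$. Replace $S$ by $B$ one strip at a time, using strips of dyadic thickness $s\asymp\min(t,\ell)/(100R^3)$. By Lemma 1(b), the profile on the thicker side of each strip is $(H,s)$-regular. There are $t/s$ strips and at most $CR(t/s)^{2/3}$ cells. So Lemma 2 and (3) give (7).

It remains to derive (T$_t$) for $S=G$ and $t>\ell$ from both statements at scale $s=t/M$, where $M\asymp\tau^{1/4}$ is dyadic. Let $\lambda$ attain $\Phi_t(d)$. For the $j$th strip and a displacement $\Delta$, put
$$\xi_j=\frac{G_j+\Phi_s(\Delta)}{\sqrt\tau s^{1/3}},\qquad Y_j=\frac{G_j+\lambda\Delta-\lambda^2s}{\sqrt\tau s^{1/3}}.$$
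We must bound $\sum_jY_j$ by $zM^{1/3}$ along every path. The slopes $\lambda$ and $\lambda\pm s^{-1/3}$ give
$$Y_j\le\xi_j,\qquad Y_j\le\xi_j+1-|\Delta-2\lambda s|/(\sqrt\tau s^{2/3}).$$

Suppose $|d|\le z\ell^3$. The number of relevant pairs of lattice points is polynomial in $z\ell$. So all $\xi_j\le zM^{1/7}$, except with probability $e^{-z^{1/20}}$. On this event a path with positive total has $\sum_j|\Delta_j-2\lambda s|\le z\tau s^{2/3}$. Call strip $j$ *bad* if $Y_j>z/M$ on some path obeying this constraint. The strips are bad independently, and the desired bound holds if at most $M^{1/7}$ are bad.

- If $z\le M^2$, badness implies the failure of one test, with linear $f$ and $g$, on a window of length $C(\Omega_tM^{-1/3}+\tau^2)s^{2/3}$. By (2), $B^s$ passes this test w.o.p. By (7), a strip is therefore bad with probability at most $\ell^{-\gamma/2}$.
- If $z>M^2$, then (T$_s$) and a union bound show that a strip is bad with probability at most $\exp(-\frac12(z/M)^{1/20})$.

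In both cases, the probability of more than $M^{1/7}$ bad strips is at most $e^{-z^{1/20}}$.

If $|d|>z\ell^3$, apply the first union bound with $|d|\ell^{-3}$ in place of $z$. Since $\sum_j|\Delta_j-2\lambda s|\ge|d|/2$, no path then has positive total. The lower tail follows by the same count of bad strips along the straight path. ∎

## 4. Smoothing by the Brownian model

**Lemma 4 (strong Feller property).** Let $\ell^{1/2}\le t\le\ell^2$, $W\le R\le\ell^{1/1000}$ and $|I|=Rt^{2/3}$. Let $f,f'$ have the same support, contained in $I$.

(a) W.o.p. $|fB^t(y)-fB^t(y')|\le R^C|y-y'|^{1/2}$ on $I$.

(b) If $|f-f'|\le wt^{1/3}$ with $w\ge1/\ell$, the laws of $fB^t|_I$ and $f'B^t|_I$ are within $R^Cw^{1/3}$ in total variation.

*Proof.* By scaling take $c=1$. Use units $t^{2/3}$ for space and $t^{1/3}$ for height, with $I=[0,R]$. Position $y$ corresponds to melon time $t+yt^{2/3}$, and we subtract from the melon the linear centering of $B^t$. Put $N=\lceil R^4\rceil$. We need two facts on $|y|\le2R$.

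*Increments.* After subtracting the common spectral edge, whose slope is at most $2R$, each of the top $N+1$ lines w.o.p. has increments at most $(\log\ell)^C|y-y'|^{1/2}$. Indeed, the Ornstein–Uhlenbeck version of Dyson's process is stationary and reversible. Subtracting its backward equation from its forward equation expresses each increment as half the difference of two Brownian increments. Rigidity controls the change of variables back to Dyson Brownian motion.

*Gaps.* For $\ell^{-1}\le g\le1$, the probability that two of these lines come within $g$ is at most $R^Cg$. To see this, let $\varphi$ be the vector of edge-scaled Hermite functions, so that $|\varphi|^2$ is the eigenvalue density. Its coordinates satisfy $-\varphi_i''=q_i\varphi_i$ with $q_i(x)\le|x|$. Integrating by parts against a cutoff and using (I3) bounds $\int|\varphi'|^2$ and $\sup|\varphi|^2$ by $R^C$ on $|x|\le N$. The two-point function is at most $|\varphi(x)|^2|\varphi(x)-\varphi(x')|^2$. So a gap below $3g$ at a fixed time has probability at most $R^Cg^3$. Sum over a time grid of mesh $g^2/R$.

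Let $X_i(y)$ be the last passage value in the melon from the data $f$ to $(y,i)$. Thus $X_1=fB^t$. By (I1), rigidity, the increment bound and Cauchy–Schwarz, w.o.p.
$$X_1-X_{N+1}\ge C^{-1}N^{2/3}-(\log\ell)^C\sqrt{NR}\ge2\qquad\text{on }[-1,R].$$
A path of length $r\le1$ in the top $N$ lines has weight at most $R^3\sqrt r$ in absolute value. Hence a path to $(y,1)$, $y\in I$, that spends less than $r_*=R^{-7}$ in those lines is at least 1 below optimal. This gives (a) for $|y-y'|\le r_*$, and chaining gives the rest.

For (b), comparison with $f\wedge f'$ reduces us to $f\le f'\le f+w$. We may assume $w\le R^{-20}$. Let $Y_i$ be the passage values from $f'$ when the top $N$ lines receive an extra drift $-w/r_*$ on $[-1,R]$. By the previous paragraph, $Y_1\le X_1$ on $I$ w.o.p. Define the adapted processes
$$Z_i=X_i\vee Y_i,\qquad \mathcal A_i'(y)=\mathcal A_i(y)-1_{i\le N}\frac w{r_*}\int_{-1}^y1\{Y_i>X_i\}.$$
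The process $Z_i-\mathcal A_i'$ is nondecreasing. This is clear on each component of $\{Y_i>X_i\}$, and between two points of the complement it follows from monotonicity of $X_i-\mathcal A_i$. It is locally constant where $Z_i>Z_{i+1}$, because whichever of $X_i,Y_i$ attains the maximum is then not being reflected. By uniqueness for Skorokhod reflection, $Z$ is the passage profile from $f'$ in the environment $\mathcal A'$.

Since $Z_1=X_1$ on $I$ w.o.p., it remains to compare the laws of $\mathcal A$ and $\mathcal A'$. We have $|\mathcal A_i'-\mathcal A_i|\le2wR^8$. Stop when rigidity fails or when a gap among the top $N+1$ lines falls below $g=w^{1/3}$. Until then, $\mathcal A'$ solves Dyson's equation with an extra adapted drift of Euclidean norm at most
$$R^Cw\Big(1+\sum_{i\le N}\sum_{j\ne i}(\mathcal A_i-\mathcal A_j)^{-2}\Big)\le R^Cw/g^2 .$$
Girsanov's theorem and pathwise uniqueness bound the total variation distance by $R^C(g+w/g^2)$. ∎

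Brownian lines with different drifts commute in law, as kernels. Indeed, if two lines have sum $\Sigma$ and difference $Z$, their kernel is
$$\tfrac12\big(\Sigma(y)-\Sigma(x)\big)+\max_{[x,y]}Z-\tfrac12\big(Z(x)+Z(y)\big).$$
This is unchanged by $Z\mapsto Z-2M$, which reverses the drift by (I4).

For the rest of this section let $\ell^{3/4}\le T\le K^3\ell$, $W\le R\le K$ and $|I|=RT^{2/3}$. For a large absolute constant $C_0$, put $r_0=R^{-C_0}T^{2/3}$ and
$$Q(x,y)=\mathfrak B_J(x,y)-\sqrt{J/r_0}\,(y-x)+\xi,$$
where $\xi$ is independent and uniform on $[0,\sqrt{r_0}]$. The kernel $Q$ commutes with $B^T$.

**Lemma 5 (extrapolation).**

(a) For some $q=q(\eta)$, $\|B^T(1-Q)^q\|_{T,100R}\le\ell^{-10}$.

(b) Shifting $B^T$ by $a$ in height and $b$ in space, and changing its thickness by $s$, changes it in this norm by at most $R^C(|a|T^{-1/3}+|b|T^{-2/3}+|s|/T)+\ell^{-9}$.

*Proof.* Let $V$ be $Q$, or else a height shift, a space shift or a block $B^s$ of scaled size at most $R^{-C_0}$. By (2), w.o.p. $V(x,x+d)\le T^{1/3}-R^2T^{-1/3}|d|$. So the proof of Lemma 1(a) applies with boundedly many factors $V$ inserted.

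By commutativity, $B^T(1-V)^q$ is a product of $q$ factors $B^{T'}(1-V)B^{T''}$ with $T',T''\asymp T/q$. Let $I_0$ be the test interval. Restrict the input of each $V$ to $4I_0$, and all other junctions to $2I_0$.

For any input, the profile $h$ after $B^{T'}$ satisfies Lemma 4(a). With (2), this gives $|hV-h|\le R^{C-C_0/3}T^{1/3}$ on $2I_0$, w.o.p. By Lemma 4(b), if $C_0$ is large, each factor is a signed transition kernel of total variation at most $1/R$. These bounds multiply. Taking $q$ with $W^{-q}\le\ell^{-11}$ proves (a) for every such $V$.

For (b), view a test probability as a function $p$ of one of the three scaled parameters. We have shown that its $q$th differences, with steps up to $h_0=R^{-C_0}$, are $O(\ell^{-10})$. Marchaud's inequality now gives $|p(h)-p(0)|\le C_q(h/h_0+\ell^{-10})$. The proof of that inequality only doubles the step, so it also applies to the discrete parameter $s$. ∎

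On a window of length $W^2t^{2/3}$ we have $|B^t|\le W^4t^{1/3}$ w.o.p., so a height dilation is sandwiched between height shifts. Hence, for rounded $\theta,\theta'$ and $\ell^{3/4}\le t\le\ell$,
$$\|B_\theta^t-B_{\theta'}^t\|_{t,W^2}\le W^C|\theta-\theta'|+\ell^{-8}.\tag{8}$$

By Lemma 5(a), we may replace $B^T$ by a bounded linear combination of the kernels $B^TQ^j$, $1\le j\le q$. Fix $j$, and from now on write $J$ for the total number of lines in $Q^j$. Call these lines $b_1,\dots,b_J$, drifts included.

Let $f$ be supported in $I$. Restrict $fB^T$ to $50I$, add the uniform levels, and let $X_i$ be the profile after line $i$. We call $h=X_J$ a *$Q$-profile*. W.o.p., for $i\ge J-2$ and $y,y'\in20I$:
$$\begin{gathered}\text{optimal paths for }X_i(y)\text{ start to the left of }y-r_0/2,\\ |X_i(y)-X_i(y')|\le H|y-y'|^{1/2}\quad\text{if }|y-y'|\le r_0/2 .\end{gathered}\tag{9}$$
Indeed, by (2), a path shorter than $r_0/2$ loses at least $C^{-1}\tau^{3/2}\sqrt{r_0}$ against one of length $jr_0$. The input is $(C\tau,r_0^{3/2})$-regular and cannot compensate for this. The second claim follows from the first and (2). The mirror statements hold for $Q^jB^Tg$.

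**Lemma 6.** If $g$ is supported in $I$, $f$ is supported in $2I$, and $t_0\le t\le T$, then $\mathbb E\,\mathcal N_t(f,B^Tg)\le R^C(t/T)^{1/3}$.

*Proof.* The contribution of each cell to $\mathcal N_t$ is a difference of two test indicators. So we may replace $B^Tg$ by a $Q$-profile $h'$. Rescale to $t=1$. We may assume $r_0\ge10J\Lambda^2$, since otherwise the total number of cells gives the bound.

Let $m=\sup(f+h')$. A nonzero count requires $|m|\le\Lambda$. Given everything but $\xi$, this has probability at most $2\Lambda/\sqrt{r_0}$. It therefore suffices to bound by $\tau^C$ the expected number of cells whose supremum exceeds $m-2\Lambda$.

Fix a cell. Let $\psi$ equal $3\Lambda$ on it and decrease linearly to 0 over a distance $J\Lambda^2$ on each side. Subtract $\psi$ from all $J$ lines; this shift has bounded Cameron–Martin norm. A path from $y$ to $z$ gains $\psi(y)-\psi(z)$. By (9), $h'$ rises by $3\Lambda$ on the cell, and it does not rise outside $\operatorname{supp}\psi$.

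So the cell is within $2\Lambda$ of maximal with probability at most $\tau\,\mathbb P(E)$ plus a negligible term. Here $E$ is the event that the supremum over $\operatorname{supp}\psi$ strictly exceeds the supremum outside it. At most $CJ\Lambda^2$ of these events can occur together. ∎

## 5. Linearization

**Lemma 7.** Fix an integer $A\ge10$, and let $\kappa$ be small in terms of $A$. Let $S$ be $\varepsilon$-close, and let $t\in[\ell/2,K^3\ell]$ be a multiple of $K^{-A}\ell$. Let $f$ be supported in an interval $I$ of length $K^3\ell^{2/3}$. Then $fS^t$ and $fB^t$ can be coupled to differ by at most $CK^{-A}\ell^{1/3}$ on $I$, except with probability $CK^{-A}$.

*Proof.* Rescale to $\ell=1$ and put $w=K^{-A}$. By Lemma 1(b), it suffices to couple the values at $d\le K^{2A+4}$ equally spaced points $y_i$. By Strassen's theorem and mollification, it suffices to compare, to accuracy $Cw$, expectations of functions $\phi$ of these values with $|\partial^\alpha\phi|\le Cw^{-|\alpha|}$ for $|\alpha|\le4$.

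Exchange strips of thickness $s=K^{-50A}$ one at a time. Given everything outside a strip $\Gamma$, the values are $Y_i=\sup(h+\Gamma+g_i)$. By (6), $Y_i$ is w.o.p. within $\Lambda s^{1/3}$ of $\sup(h+g_i)$. Expand $\phi$ to third order around the latter values.

The event $\{Y_i\le a_i,\ i\in P\}$ is a single test, with $g=\max_{i\in P}(g_i-a_i)$. So by (7), the truncated joint moments of order at most three agree in the two models up to $\varepsilon K^{CA}$. The total error is at most
$$CK^3s^{-1}d^4w^{-4}\big(\varepsilon K^{CA}+\Lambda^4s^{4/3}\big)\le Cw.\qquad∎$$

**Proposition 8.** If $S$ is $\varepsilon$-close and $k\le K$, then
$$\Big\|S^{k\ell}-B^{k\ell}-\sum_{i=0}^{k-1}B^{i\ell}(S^\ell-B^\ell)B^{(k-1-i)\ell}\Big\|_{k\ell,W^2}\le\varepsilon/K .$$
In the $i$th term, $S^\ell$ is the block $[i\ell,(i+1)\ell]$.

*Proof.* Put $E_i=(S^\ell-B^\ell)B^{(k-1-i)\ell}$. By telescoping, the expression equals $\sum_{i\ge1}(S^{i\ell}-B^{i\ell})E_i$. All junctions may be restricted to an interval of length at most $K\ell^{2/3}$. With $s=K^{-A_1}\ell$, write
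$$S^{i\ell}-B^{i\ell}=S^{i\ell-s}(S^s-B^s)+(S^{i\ell-s}-B^{i\ell-s})B^s .$$

For the first term, treat the two summands of $E_i$ separately. Lemmas 1(b) and 2 bound each by $C\varepsilon(\ell/s)^{1/6}\,\mathbb E\mathcal N_s$. When the next block is $B^\ell$, Lemma 6 gives $\mathbb E\mathcal N_s\le K^C(s/\ell)^{1/3}$. When it is $S^\ell$, the same bound holds up to $\varepsilon K^{CA_1}$, by (7), since $\mathcal N_s$ is a signed sum of at most $K^{CA_1}$ tests. So for a large absolute $A_1$, this term contributes at most $\varepsilon K^{-3}$.

For the second term, (7) gives $|\langle h|E_i|g\rangle|\le\varepsilon K^C$ for every $h$ supported in the window. Apply Lemma 7, with an absolute $A\gg A_1$, and then apply Lemma 4(b) to $B^s$. The two laws of $h$ are then within $K^{C+CA_1-A/3}$ in total variation. So this term also contributes at most $\varepsilon K^{-3}$. ∎

## 6. The effect of one strip

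In this section we rescale to $\ell=1$, using units $\ell^{2/3}$ for space and $\ell^{1/3}$ for height. Brownian motions remain standard.

For continuous $h,h'$ put $U=-h-h'$ and $V=h-h'$. An *episode* is an interval $[y,y']$ that begins when $U$ falls to $D$ and ends when $U$ next reaches $2D$. Its *weight* for a model $S$ is
$$\pi_S=\mathbb P\Big(\sup_{x,x'\in[y,y']}\big[h(x)+S_{[0,1]}(x-y,x'-y)+h'(x')\big]\le0\Big).$$
The weight depends only on the increments of $h,h'$ during the episode. It is negligible if $U$ reaches $-D$.

Take $h,h'$ to be independent Brownian motions. Let $\sigma$ be the duration of an episode and $\nu$ the increment of $V$ across it. Let $\mu_S$ be the law of $(\sigma,\nu)$, weighted by $\pi_S$ and restricted to $\sigma\le D^3$, $|\nu|\le D^2$. Its mass is at most $3/4$. Define
$$m(S)=\int(1,\nu,\nu^2,\sigma)\,d\mu_S\in\mathbb R^4 .$$
Since $D^3\le W$,
$$\|\mu_S-\mu_{S'}\|_{TV}\le\|S^1-S'^1\|_{1,W},\qquad|m(S)-m(S')|\le W^2\|S^1-S'^1\|_{1,W}.\tag{10}$$

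**Proposition 9.** Let $S,S'$ be $\varepsilon$-close, let $\delta=|m(S)-m(S')|$, and let $0\le j\le K$. Then
$$\|B^j(S^1-S'^1)B^j\|_{j+1,W^8}\le W^C\big((j+1)\delta+\varepsilon(j+1)^{-13/12}\big).$$

*Proof.* For $j\le W^C$ this follows from (7). Otherwise apply Lemma 5(a) on both sides, with $R=2W^8$. We must bound $|\mathbb E\langle h|S^1-S'^1|h'\rangle|$ for independent $Q$-profiles $h,h'$, restricted to $4I$. Here $r_0\ge j^{2/3}W^{-C}$ and $|I|\le W^Cj^{2/3}$. Choose dyadic $r_1\asymp r_0^{3/4}$ and $r_{\min}\asymp D^{20}$. We may assume $r_1\ge r_{\min}$.

**Step 1: factorization.** If $\min U<-D$, all products below are negligible. Otherwise, by Lemma 1(a), all episodes lie in $2I$ w.o.p.

By (5) and (9), the test can fail only through pairs $x,x'$ with $U(x)\le\Lambda$ and $|x-x'|\le\Lambda$. Such an $x$ lies in an episode, at distance more than $10\Lambda$ from its ends. By Lemma 1(c), the test probability factors over episodes, up to a negligible error.

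For the lattice model, moving an episode to start at 0 involves a translation by less than one period. This changes $h$ and $h'$ by at most $CH\ell^{-1/3}$. So $\prod\pi_S$ lies between the test probabilities at levels $\pm CH\ell^{-1/3}$. Averaging over $\xi$, the resulting error is at most $CH\ell^{-1/3}\le\varepsilon K^{-2}$.

Now telescope:
$$\prod\pi_S-\prod\pi_{S'}=\sum_{\text{episodes}}\Big(\prod_{\text{earlier}}\pi_S\Big)(\pi_S-\pi_{S'})\Big(\prod_{\text{later}}\pi_{S'}\Big).$$
For an integer $x\in3I$, let $\Delta_x$ be the sum of the terms whose marked episode begins in $[x,x+1)$.

**Step 2: resampling.** Fix $x$ and work on $[x-r_1,x+r_1]$. Let $\mathcal E$ be the event that $X_{J-1}-X_{J-2}\ge\Lambda\sqrt{r_1}$ at $x-r_1$. Let $P$ be the increase of $X_J-b_J$ since $x-r_1$. Put
$$Y=X_{J-1}-P\,1_{\mathcal E},\qquad\varrho=h-Y\ \ge\ X_J-X_{J-1}.$$
Define $\varrho'$ symmetrically from $h'$. For dyadic $r\in[r_{\min},r_1]$, call $x$ *$r$-clean* if $\varrho(x-r)$ and $\varrho'(x+r)$ are both at least $\Lambda\sqrt r$. By (9), both then stay above $\Lambda\sqrt r/2$ on $[x-r,x+r]$, w.o.p.

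*Claim.* Let $[a,b]\subset[x-r,x+r]$. Condition on $\mathcal E$, its mirror image, and $h,h',\varrho,\varrho'$ outside $(a,b)$. On the event that $x$ is $r$-clean, $h$ and $h'$ on $[a,b]$ are independent Brownian bridges, up to a negligible error in expectations.

On $\mathcal E^c$, $h$ is the line $b_J$ reflected off the independent process $Y$. Given $Y$ and no reflection in $[a,b]$, it is a bridge conditioned to stay above $Y$. This conditioning is negligible.

On $\mathcal E$, w.o.p. $X_{J-1}$ has the increments of $b_{J-1}$ throughout, so we may treat it as free. Then $h+Y$ is a Brownian motion with drift, independent of $\varrho$. By (I4), $\varrho$ is a Brownian motion until it hits 0, and a Bessel(3) process afterwards, with variance 2 in both cases. Given these paths, $P(x+r_1)$ is uniform on $[0,\varrho(x+r_1)]$ if $\varrho$ has vanished, and is 0 otherwise.

Thus, provided $\varrho>0$ on $[a,b]$, the paths inside $(a,b)$ do not affect the law of the continuation. On that event $(h,Y)$ is a pair of bridges conditioned not to meet, and again the conditioning is negligible. The same argument applies to $h'$, proving the claim.

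**Step 3: probabilities.** Put $s=D\sqrt r$ and $E_r=\{U(x)\le s,\ \min U\ge-s\}$. We claim that
$$\mathbb P(E_r)\le D^C(r/r_0)^{3/2},\qquad\mathbb P(E_r,\ x\text{ is not }r\text{-clean})\le D^Cr^3r_0^{-21/8}.\tag{11}$$

First, let $\lambda_i$ be the top eigenvalue of the $i$th minor of a GUE matrix $M$ of variance $T$ and size at most $J+2$. Let $z_i$ be the component of column $i+1$ along the corresponding eigenvector. It is a complex Gaussian of variance $T$, independent of the $i$th minor. Positivity of a $2\times2$ minor gives $|z_i|^2\le2\|M\|(\lambda_{i+1}-\lambda_i)$. Also $2\|M\|\le H\sqrt T$ w.o.p. Consequently:

$(*)$ Each constraint $\lambda_{i+1}-\lambda_i\le s$ costs a factor $Hs/\sqrt T$, conditionally on the $i$th minor.

Regard the first line of $h'$ as line $J+1$. Let $\lambda_i$ be the passage value from $(x-r_0/4,1)$ to $(x,i)$. By (9), the optimal path for $X_i(x)$ crosses the one for $\lambda_{i+1}$. Exchanging their ends gives
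$$\lambda_{i+1}-\lambda_i\le X_{i+1}(x)-X_i(x)\quad(i=J-2,J-1),\qquad\lambda_{J+1}-\lambda_J\le U(x)-\min U .$$
The mirror inequalities hold for passage values to the right of $x$, which use independent increments.

On $E_r$, one gap on each side is therefore at most $2s$. Also $|U(x)|\le s$, which costs a further factor $2s/\sqrt{r_0}$ because of $\xi$. With (I2) and $(*)$, this proves the first bound.

For the second bound, by symmetry and (9) we may assume $\varrho(x)\le s$. Then $X_J(x)-X_{J-1}(x)\le s$. So adding both lines $J$ and $J-1$ in front of $h'$ raises its value at $x$ by at most $3s$. Hence two gaps on the right are at most $3s$. Together with the level, this costs $H^C(s/\sqrt{r_0})^3$. On the left there are two cases.

- On $\mathcal E^c$, three consecutive gaps are at most $2\Lambda\sqrt{r_1}$, $s$ and $2s$. This costs $D^Cs^2r_1^{1/2}r_0^{-3/2}$.
- On $\mathcal E$, use only lines $J-1,J,J+1$, started at $x-r_1$. The condition $\varrho(x)\le s$ forces both the increment of $b_{J-1}-b_J$ and its running maximum to lie within $s$ of $\varrho(x-r_1)$. This has probability at most $Cs^2/r_1$, and under (I2) it is an event about the first two minors. The crossing argument bounds the next gap by $2s$. By $(*)$, the total cost is $D^Cs^3r_1^{-3/2}$.

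Both costs are at most $D^Cs^3r_0^{-9/8}$. This proves (11).

**Step 4: expansion.** Suppose $x$ has a clean radius, and let $r$ be the largest one. Let $a$ and $b$ be the first and last integers in $[x-r,x+r]$ at which $U>2D$. A Brownian bridge w.o.p. does not lie in $[-D,2D]$ at $D^3$ consecutive integers. So we may assume that $a$ and $b$ are within $D^3$ of the ends.

The choice of $(r,a,b)$ and the weights of the outer episodes are determined by the data outside $(a,b)$. Condition on these data. By (9), we may assume that the increments of $U$ and $V$ over $[a,b]$ are at most $3H\sqrt r$. We may also assume that $U(a)\le4H\sqrt r$, since otherwise there is no episode in $(a,b)$, and that $U\ge-D$ outside $(a,b)$. These conditions imply $E_r$ w.o.p.

Let $p_t$ be the centered Gaussian density of variance $2t$. Suppose the marked episode begins at $y$ and has data $(\sigma,\nu)$. Suppose $(a,b)$ contains $i$ earlier and $i'$ later episodes, with summed data $(\sigma_-,\nu_-)$ and $(\sigma_+,\nu_+)$. Put
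$$d=U(a)+(i-1)D,\quad d'=U(b)+i'D,\quad t=y-a-\sigma_-,\quad t'=b-y-\sigma-\sigma_+ .$$
Under the free law, $U$ and $V$ are independent Brownian motions between episodes. By the claim, the strong Markov property and the reflection principle, the conditional expectation of the inner part of $\Delta_x$ is
$$\sum_{i,i'}\int_x^{x+1}\!dy\int F\;d\mu_S^{*i}(\sigma_-,\nu_-)\,d(\mu_S-\mu_{S'})(\sigma,\nu)\,d\mu_{S'}^{*i'}(\sigma_+,\nu_+),$$
where
$$F=\frac{\frac dt\,p_t(d)\,\big[p_{t'}(d'-2D)-p_{t'}(d')\big]}{p_{b-a}(U(b)-U(a))}\cdot\frac{p_{t+t'}(V(b)-V(a)-\nu_--\nu-\nu_+)}{p_{b-a}(V(b)-V(a))}.$$
The cutoffs in $\mu_S$ cause negligible errors. So does the restriction to $i,i'\le D$, because the bridge w.o.p. does not cross $[D,2D]$ that often without visiting $-D$.

Now $t,t'=r+O(D^4)$, the spatial arguments are shifted by $O(D^3)$, and $r\ge r_{\min}$. These perturbations change the Gaussian exponents by $O(1)$. Since $(U(b)-U(a))^2\le2U(a)^2+2U(b)^2$, the exponential factors in $F$ have bounded ratio. The mean value theorem, applied to the bracket, then gives
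$$|\partial_\sigma^k\partial_\nu^lF|\le D^Cr^{-3/2-k-l/2}\qquad(k,l\le3).$$
Expand $F$ in $(\sigma,\nu)$, keeping the monomials $1,\nu,\nu^2,\sigma$. The remainder is at most $D^Cr^{-3}$. By (10), the conditional expectation has absolute value at most $D^C(\delta+\varepsilon r^{-3})$.

If $r<r_1$, then $x$ is not $2r$-clean and the second bound in (11) applies. If $r=r_1$, the first bound gives the same estimate, since $(r_1/r_0)^{3/2}\asymp r_1^3r_0^{-21/8}$. Summing over $r$,
$$\big|\mathbb E[\Delta_x;\ x\text{ has a clean radius}]\big|\le D^C\big(\delta+\varepsilon r_0^{-21/8}\big).$$

**Step 5: the remaining episodes.** By Lemma 2, $|\pi_S-\pi_{S'}|\le C\varepsilon(1+\text{length})$ for any episode. Suppose $\min U\ge-D$. By the claim, w.o.p. no integer in an episode, more than $2D^3$ after its start, is $r_{\min}$-clean.

So the episodes not covered by Step 4 contribute at most $C\varepsilon D^3$ times the number of integers that satisfy $E_{r_{\min}}$ and are not $r_{\min}$-clean. By (11), the expected contribution is at most $\varepsilon D^C|I|r_0^{-21/8}$.

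Altogether the bound is $D^C|I|(\delta+\varepsilon r_0^{-21/8})\le W^C(j\delta+\varepsilon j^{-13/12})$. ∎

We now return to unscaled units.

**Corollary 10.** For $S,S'$ as above and $k\le K$,
$$\|S^{k\ell}-S'^{k\ell}\|_{k\ell,W^2}\le W^C\big(k^2|m(S)-m(S')|+\varepsilon k^{-1/12}\big).$$

*Proof.* By Proposition 8, it suffices to bound the terms $B^{i\ell}(S^\ell-S'^\ell)B^{(k-1-i)\ell}$. Let $j=\lfloor\min(i,k-1-i)/2\rfloor$. We claim that this term is at most $W^C((j+1)/k)^{1/3}$ times the bound of Proposition 9.

If $j+1\ge k/W^7$, the window in that proposition is wide enough for it to apply directly. Otherwise, consider the $2j+1$ strips centered on strip $i$. On one side of them lies a Brownian block of thickness at least $k\ell/4$, whose profile is $(H,(2j+1)\ell)$-regular by Lemma 1(b). Lemmas 2 and 6 then give the claim.

Finally, $k^{-1/3}\sum_{j\le k}(j+1)^{-3/4}\le Ck^{-1/12}$. ∎

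## 7. Proof of the Main Proposition

**Matching the four numbers.** Write $m(\theta)=m(B_\theta)$. By (8) and (10), this map is within $W^C\ell^{-1/4}$ of a continuous one; the error comes from rounding $\theta_4$. Let $\zeta=W^{C_1}\ell^{-\gamma}$, with $C_1$ chosen below. By (8), $B_\theta$ is $W^C\zeta$-close whenever $|\theta|\le\zeta$.

Let $t=k\ell$ with $k\le K$, and let $y\in\{-1,0,1\}$. By (I3), the distribution function of $t^{-1/3}B_\theta^t(0,yt^{2/3})$ is locally within $O(\ell^{-1/4})$ of a Tracy–Widom one with
$$\text{scale }\ e^{\theta_3}(1+\theta_4)^{1/3},\qquad\text{location }\ k^{2/3}\theta_1-\frac{e^{\theta_3}(y-k^{1/3}\theta_2)^2}{4(1+\theta_4)} .$$
As functions of $(k^{2/3}\theta_1,k^{1/3}\theta_2,\theta_3,\theta_4)$, the scale and the three locations have invertible derivative at 0. Hence, for $|\theta|=\zeta$ and $s\in[0,1]$,
$$C^{-1}\zeta\le\|B_\theta^{t}-B_{-s\theta}^{t}\|_{t,W^2}\le W^C\big(k^2|m(\theta)-m(-s\theta)|+\zeta k^{-1/12}\big),$$
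where the upper bound is Corollary 10. Taking $k$ to be a large fixed power of $W$ gives
$$|m(\theta)-m(-s\theta)|\ge W^{-C_2}\zeta,$$
with $C_2$ independent of $C_1$.

On the sphere $|\theta|=\zeta$, this gives a homotopy from $m(\theta)-m(0)$ to an odd map, avoiding the open ball of radius $W^{-C_2}\zeta$. By Borsuk's theorem, the continuous approximation of $m-m(0)$ has odd degree. Its image therefore contains the ball of half that radius.

By (10), $|m(G)-m(0)|\le W^2\ell^{-\gamma}$. So with $C_1=C_2+3$ there is a $\theta$ such that
$$|\theta|\le\zeta,\qquad|m(G)-m(\theta)|\le W^C\ell^{-1/4}.$$

**Contraction.** For dyadic $t$, Corollary 10, (7) and (8) give
$$\|G^t-B_\theta^t\|_{t,W^2}\le W^C\ell^{-\gamma}\times\begin{cases}(\ell/t)^{1/12},&\ell\le t\le K\ell,\\(\ell/t)^{1/6},&\ell^{3/4}\le t\le\ell.\end{cases}$$
Since $\eta\ll\kappa$, we have $W^C\le K^{1/12-\gamma}$. So both bounds are at most $(K\ell)^{-\gamma}(K\ell/t)^{1/6}$.

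**Change of coordinates.** Put
$$c'=c(1+\theta_4),\qquad z=\frac{\theta_2\ell^{-1/3}}{c^{1/3}(1+\theta_4)},\qquad\rho=(1+\theta_4)^{2/3}(1-z),\qquad\rho'=e^{\theta_3}\sqrt\rho,$$
and let $B'$ be the reference model with parameter $c'$. Brownian scaling gives, in law,
$$B_\theta^t(\rho x,\rho y)=\rho'B'^t(x,y)+\beta'(y-x)+\alpha't,$$
where
$$\beta'=e^{\theta_3}c^{1/3}(1+\theta_4)^{2/3}\big(\sqrt{1-z}-1+z\big)=O(z),$$
$$\alpha'=\theta_1\ell^{-2/3}+e^{\theta_3}c^{2/3}(1+\theta_4)\big(2\sqrt{1-z}-2+z\big)=\theta_1\ell^{-2/3}+O(z^2).$$
This gives (4). The change of coordinates maps tests to tests, and the value of $W$ at scale $K\ell$ is below $W^2/2$. So (3) holds at the new scale.

Finally, $G$ satisfies (T$_t$) up to $K\ell$ by Lemma 3. The change of coordinates moves the parabolic bounds by $o(t^{1/3})$. Meanwhile $\tau$ increases, and $\Omega_t$ decreases, by the large factor $K^\eta$. So (T$_t$) holds for the new model. ∎

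## 8. Proof of the Theorem

**Starting the induction.** Take a dyadic $\ell_0\asymp v^{1/10}$, $c=1$, and $(\chi,u,\beta,\alpha)=(\sqrt v,v,1/\sqrt v,2\sqrt v)$. As in [BM], couple each row to a Brownian motion by the Komlós–Major–Tusnády theorem. For $t\le v^{1/5}$, on a window of length $d$, this gives
$$|G^t-B^t|\le C_\omega\,t\,v^{-1/2}\big(\log(v+d)+z\big)\tag{12}$$
except with probability $e^{-z}$. Together with (I3) and Lemma 5(b), this shows that $G$ is $\ell_0^{-\gamma}$-close at scale $\ell_0$, provided $v\ge v_0$.

**The constants.** Iterate the Main Proposition along the scales $\ell_{j+1}=K(\ell_j)\ell_j$. By (4), the parameters stay in their allowed ranges and converge to limits $\chi,u,\beta,\alpha$. The total change after step $j$ satisfies (4) with $C\ell_j^{-\gamma/2}$ on the right. In particular, $\chi\sim\sqrt v$ and $u\sim v$.

In the limiting normalization, (T$_t$) at $t=\ell_j$ gives $|\mathbb EG^t(0,y)|\le\tau t^{1/3}$ for $|y|\le t^{2/3}$. Taking $y=0$ shows that $\alpha=\mathfrak g(v)$. Taking $y=\pm t^{2/3}$ and using superadditivity gives
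$$\mathfrak g(v\pm h)\ge\mathfrak g(v)\pm\beta h-o(h)$$
along a sequence $h\to0$. By concavity, $\mathfrak g'(v)$ exists and equals $\beta$.

**Parts 1 and 2.** By [DOV, Theorem 1.5], $n^{-1/3}B^{tn}(2xn^{2/3},2yn^{2/3})$ converges to the directed landscape $\mathcal L(x,0;y,t)$, uniformly on compact sets. By scaling, this holds uniformly in $c$.

If $n<\ell_1$, the claim follows directly from (12), since by (4) the initial and limiting normalizations differ by $o(1)$ at scale $n$.

Otherwise choose $j$ with $\ell_{j+1}\le n<\ell_{j+2}$, and put $\ell=\ell_j$. Then $K\ell\le n\le K^{5/2}\ell$. By (4), the $j$th normalization differs from the limiting one by $o(1)$ at scale $n$.

Round the time interval inwards, and also outwards, to multiples of $\ell$. By Lemma 7, both rounded profiles converge uniformly on compact sets to $\sup_x[f(x)+\mathcal L(x,s;\cdot,t)]$, which is the KPZ fixed point.

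A block of at most $\ell$ rows has $G(x,x)\ge-2\tau\ell^{1/3}$ w.o.p. This follows from (5), together with the bound $-\log^2\ell$ for each of the fewer than $t_0$ leftover rows. So the true profile lies between the two rounded profiles, up to $o(n^{1/3})$. Any joint limit of the rounded profiles is an ordered pair with equal laws, so its two components coincide. This proves Part 2. Part 1 is the case where $f(0)=0$ and $f=-\infty$ elsewhere.

**Part 3.** By Part 2, the functions $\mathcal L_n(x,s;\cdot,t)$, for $x,s,t$ in a countable dense set, are jointly tight with continuous limits. Given a subsequential limit $\mathcal M$ and a finitely supported $f$, put $\mathcal K_{s,t}f=\max_x[f(x)+\mathcal M(x,s;\cdot,t)]$. These operators have four properties:

- they have KPZ fixed point marginals;
- they are independent over disjoint time intervals;
- they commute with adding constants;
- by the triangle inequality for $\mathcal M$, $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$.

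Dauvergne and Zhang [DZ, §1.1] prove that any family with these properties is given by a directed landscape, for any choice of the countable dense set. Hence $\mathcal M$ is a directed landscape. ∎
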